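\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Pu}{\mathbb{P}^1}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Eb}{\overline{E}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand*{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finite orbits in positive characteristic]{Finite mapping class group orbits in positive characteristic and bounded orbits on non-archimedean character varieties}
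\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the non-elementary rank two representations of surface groups over a field of positive characteristic that have a finite mapping class group orbit. Besides representations with finite image and those of the thrice punctured sphere, there are five explicit families, all on spheres with at most six punctures. Over a non-archimedean field, the same families account for the bounded orbits of unbounded representations.

Both results rest on an estimate that holds over every field: outside these families, the group generated by the multipliers of the local monodromies has order at most polynomial in the size of the braid group orbit. This gives lower bounds for the degrees of components of Hurwitz spaces with group $\mathrm{PSL}_2(\FF_q)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about rank two representations of surface groups whose conjugacy class has a finite orbit under the mapping class group. Over $\C$, they are the monodromy representations of algebraic isomonodromic deformations, and their classification was recently completed. We solve the corresponding problem in positive characteristic.

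Let $\Pi_{g,n}$ be the fundamental group of an oriented surface of genus $g$ with $n$ punctures, and let $k$ be an algebraically closed field. The \emph{orbit} of a representation is the orbit of its conjugacy class under the pure mapping class group. A representation $\rho:\Pi_{g,n}\to\PGL(k)$ is \emph{non-elementary} if its image preserves no set of one or two points of $\Pu(k)$. It is \emph{admissible} if moreover no puncture has trivial local monodromy. This second condition is harmless, since such a puncture can be filled in. The same words apply to representations in $\SL(k)$, through their projectivizations.

The following construction produces finite orbits. Take a complex rational function $f$ of degree $d$ and a representation $\sigma$ of $\pi_1(\Pu\setminus\{0,1,\infty\})$ in $\PGL(k)$, with local monodromies $s_0,s_1$ at $0$ and $1$. Suppose they satisfy the conditions in one line of the table.
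\[
\begin{array}{c|c|c|c|c}
d&\text{indices over }0&\text{indices over }1&\text{relations}&n\\ \hline
2&2&1,1&s_0^2=1&4\\
3&2,1&3&s_0^2=s_1^3=1&4\\
4&2,2&4&s_0^2=s_1^4=1&4\\
4&2,2&3,1&s_0^2=s_1^3=1&4,5\\
6&2,2,2&3,3&s_0^2=s_1^3=1&4,5,6
\end{array}
\]
Suppose also that the critical points of $f$ that do not lie over $0,1,\infty$ are simple, with distinct values. Let $x_1,\ldots,x_n$ be the poles of $f$ together with the unramified points over $0$ and $1$. Then $f^*\sigma$ extends to a local system on $\Pu\setminus\{x_1,\ldots,x_n\}$. A representation of $\Pi_{0,n}$ obtained in this way, for some identification of the punctured spheres, will be called a \emph{special pull-back}.

\begin{THM}[Main theorem]\label{thmA}
Suppose $k$ has positive characteristic. An admissible representation $\rho:\Pi_{g,n}\to\PGL(k)$ has a finite orbit if and only if one of the following holds.
\begin{enumerate}
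\item The image of $\rho$ is finite.
\item $(g,n)=(0,3)$.
\item $g=0$, $4\leq n\leq 6$ and $\rho$ is a special pull-back.
\end{enumerate}
\end{THM}

We obtain this from a quantitative statement, which also has content when the image is finite. The \emph{multiplier} of an element of $\PGL(k)$ is the ratio of its eigenvalues, defined up to inversion. Let $M_\rho\subset k^*$ be the group generated by the multipliers of the local monodromies of $\rho$.

\begin{THM}\label{thmB}
For every $n\geq4$ there is a constant $c_n$ with the following property. Let $k$ have any characteristic and let $\rho:\Pi_{0,n}\to\PGL(k)$ be admissible, with a finite orbit of size $D$. Let $r\leq n$ be the number of distinct conjugacy classes among its local monodromies. Then either $\rho$ is a special pull-back, or $M_\rho$ is finite and
\[|M_\rho|\leq (c_nD)^r.\]
One can take $c_4=32$.
\end{THM}

\begin{COR}\label{corC}
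Let $q\geq4$ be a prime power and $n\geq4$. Let $g_1,\ldots,g_n$ be nontrivial elements with product $1$ that generate $\mathrm{PSL}_2(\FF_q)$ or $\PGL(\FF_q)$ and belong to $r$ conjugacy classes. Suppose one of them has order $N$ prime to $q$. Unless the tuple is a special pull-back, its pure braid group orbit modulo conjugation has at least $N^{1/r}/c_n$ elements. There is no exception for $n\geq7$.
\end{COR}

The size of this orbit is the degree over $\M_{0,n}$ of the corresponding component of the Hurwitz space.

When $k$ has an absolute value, we say that the orbit of $\rho:\Pi_{g,n}\to\SL(k)$ is \emph{bounded} if each trace function is bounded on it.

\begin{THM}\label{thmD}
Suppose $k$ has a non-archimedean absolute value, in any characteristic. An admissible representation $\rho:\Pi_{g,n}\to\SL(k)$ has a bounded orbit if and only if its image is bounded, or $(g,n)=(0,3)$, or its projectivization is a special pull-back.
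\end{THM}

Part of the proof also works over $\C$. It shows that, on an infinite bounded orbit in genus zero, all simple closed curves have their traces in $[-2,2]$; see Proposition~\ref{boundedfinite}.

\medskip

Let us place these results with respect to earlier work. Over $\C$, finite orbits were classified by Lisovyy--Tykhyy \cite{LT} for $(g,n)=(0,4)$ and by Biswas--Gupta--Mj--Whang \cite{BGMW} for $g\geq1$. The remaining spheres were treated by Lam--Landesman--Litt \cite{LLL} when a local monodromy has infinite order, and Bronstein--Maret \cite{BM} completed the classification. In genus zero these works use Hodge theory, real forms or vanishing sums of complex roots of unity, and we know of no earlier classification in positive characteristic. Bounded complex orbits were described by Cantat--Loray \cite{CL} for $(g,n)=(0,4)$, and in \cite{BGMW} for $g\geq 1$. Maret \cite{Maret} classified the closely related totally elliptic representations. The coverings in our table are known: they occur in the lists of Doran \cite{Doran}, Andreev--Kitaev \cite{AK} and Diarra \cite{Diarra}.

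Over finite fields, lower bounds for orbits are a main step in the strong approximation program of Bourgain--Gamburd--Sarnak \cite{BGS}. Chen \cite{Chen1} proved congruences relating the size of an orbit to the order of a local monodromy. He obtained polynomial lower bounds for the once punctured torus over prime fields \cite{Chen1,Chen2}. Strong approximation for the four times punctured sphere is studied by Kingsbury-Neuschotz \cite{KN}. Corollary~\ref{corC} applies to all punctured spheres and all finite fields. It says nothing, however, when every local monodromy is unipotent or of small order.

The geometric part of our proof adapts an argument of Loray--Pereira--Touzet \cite{LPT}. They show that a Zariski dense complex rank two local system that is not quasi-unipotent at infinity comes projectively from a curve, using the Hodge index theorem and a theorem of Totaro. For $k=\C$ and $M_\rho$ infinite, Theorem~\ref{thmB} follows from \cite{LPT} and \cite{Diarra}. The new point is that, over a covering of $\M_{0,n+1}$, the construction needs only multiplicative relations of length $O(D)$ among the multipliers. A linear form that kills these relations can therefore play the role of a valuation, even in a finite field.

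\medskip

In section~\ref{seclocal}, we extend a representation with finite orbit to a covering of the universal curve and compute its monodromy at infinity. In section~\ref{secfib}, we show that it comes from a curve when $M_\rho$ is large. Section~\ref{seccover} determines the possible coverings and proves Theorem~\ref{thmB}. Theorems~\ref{thmA} and~\ref{thmD} are deduced in section~\ref{sectwist}. All the varieties we construct are complex; $k$ is only the field of coefficients.

\section{A local system attached to a finite orbit}\label{seclocal}
\subsection{Subgroups of $\PGL(k)$}
A nontrivial element of $\PGL(k)$ has one or two fixed points, and its centralizer preserves the set of these points. Hence a non-elementary subgroup has trivial centralizer.

A \emph{torus} $T$ is the pointwise stabilizer of a pair of points, and $N(T)$ denotes the stabilizer of the pair. The derivatives at the two points give two mutually inverse isomorphisms $T\to k^*$, which we call the \emph{coordinates} of $T$. The elements of $N(T)\setminus T$ are involutions and act on $T$ by inversion. The centralizer of $h\in T\setminus\{1\}$ is contained in $N(T)$, and it equals $T$ if $h^2\neq1$.

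\begin{lemma}\label{groups}
Let $G<\PGL(k)$ be finitely generated and non-elementary. Let $T$ be a torus and suppose $G\cap T$ contains an element $h$ with $h^4\neq1$.
\begin{enumerate}
\item A normal subgroup of $G$ contained in $N(T)$ is trivial.
\item In some finite quotient of $G$, the image of $G\cap N(T)$ has index at least $3$.
\end{enumerate}
\end{lemma}
\begin{proof}
No nonempty subset of $T\setminus\{1\}$ is invariant under conjugation by $G$, since $G$ would preserve its two fixed points. Let $K\subset N(T)$ be normal in $G$. If $s\in K\setminus T$, then $K$ contains $shs^{-1}h^{-1}=h^{-2}$. The elements of $K$ of order greater than $2$ would then form such an invariant subset. So $K\subset T$, and $K\setminus\{1\}$ must be empty. This proves (1).

In particular $G\cap N(T)$ is not normal in $G$, so there are $g_1,g_2,g_3\in G$ in distinct left cosets. Choose a basis in which $T$ is diagonal, and lift the elements of $G$ to $\SL(k)$, up to sign. Take a finitely generated ring that contains the entries of all these lifts and the inverses of the nonzero entries of the $g_i^{-1}g_j$. Its quotient by a maximal ideal is a finite field. For $i\neq j$, the reduction of $g_i^{-1}g_j$ is still neither diagonal nor antidiagonal. This proves (2).
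\end{proof}

\subsection{Extension to the universal curve}
Until the end of section~\ref{secfib}, we fix $n\geq4$ and an admissible $\rho:\Pi_{0,n}\to\PGL(k)$ with an orbit of finite size $D$.

Forgetting the point $x_0$ of a configuration $(x_0,\ldots,x_n)$ gives a fibration $\M_{0,n+1}\to\M_{0,n}$ and Birman's exact sequence
\[1\to\Pi_{0,n}\to\pi_1(\M_{0,n+1})\to\pi_1(\M_{0,n})\to1.\]
The last group is the pure mapping class group, with its usual outer action on $\Pi_{0,n}$. The stabilizer of the class of $\rho$ defines a connected covering $B\to\M_{0,n}$ of degree $D$. Put $E=B\times_{\M_{0,n}}\M_{0,n+1}$.

We extend $\rho$ as in Cousin \cite[section 2.3]{Cousin}. Since its image has trivial centralizer, for each $\beta\in\pi_1(E)$ there is a unique $\hat\rho(\beta)\in\PGL(k)$ such that
\begin{equation}\label{ext}
\rho(\beta\alpha\beta^{-1})=\hat\rho(\beta)\rho(\alpha)\hat\rho(\beta)^{-1},\qquad\alpha\in\Pi_{0,n}.
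\end{equation}
By uniqueness, $\hat\rho$ is a representation of $\pi_1(E)$ that extends $\rho$. Its image $G$ is finitely generated and non-elementary.

\subsection{Monodromy at the boundary}\label{boundary}
The moduli space $\Mb_{0,n+1}$ of stable curves is smooth and projective of dimension $n-2$. Its boundary has simple normal crossings. The components $\Delta_I$ are indexed by the subsets $I\subset\{1,\ldots,n\}$ with $2\leq|I|\leq n-1$. A meridian of $\Delta_I$, that is a small loop around it, acts on $\Pi_{0,n}$ as a Dehn twist along a curve bounding a disk that contains the $x_i$, $i\in I$, and none of the other $n+1-|I|$ points.

Let $p:\Eb\to\Mb_{0,n+1}$ be the normalization in $E$. It is finite of degree $D$. Near a point $y\in\Eb$, it is dominated by a covering of a polydisk obtained by extracting roots of the coordinates. So $y$ has arbitrarily small neighborhoods $V$ such that $V\cap E$ is connected with abelian fundamental group, and each $\Delta_I$ through $p(y)$ has irreducible preimage in $V$.

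It follows that distinct components $F$ of $p^{-1}(\Delta_I)$ are disjoint. If $e_F\leq D$ is the ramification index along $F$, then
\[F^\sharp:=e_FF\]
is a Cartier divisor, equal to $p^*\Delta_I$ near $F$. We call these $F$ the \emph{boundary components}. A meridian of $F$ covers a meridian of $\Delta_I$ with degree $e_F$.

Choose multipliers $\lambda_1,\ldots,\lambda_r$ for the $r$ conjugacy classes of local monodromies of $\rho$. For $u\in\Z^r$, put $\lambda^u=\prod\lambda_i^{u_i}$ and $\|u\|=\sum|u_i|$.

\begin{lemma}\label{meridian}
Let $m$ be the image under $\hat\rho$ of a meridian of $F$. Suppose $m$ lies in a torus $T$ and $m^2\neq1$. For each coordinate $\chi$ of $T$, there is $u\in\Z^r$ with $\|u\|\leq n$ and $\chi(m)=\lambda^{e_Fu}$.
\end{lemma}
\begin{proof}
The meridian acts on $\Pi_{0,n}$ as the $e_F$-th power of the twist along a curve $c$. The group $\Pi_{0,n}$ is generated by the fundamental groups $\Pi'$, $\Pi''$ of the two sides of $c$, where the first side contains the base point $x_0$. Both groups contain $c$. For a suitable orientation of $c$, the twist fixes $\Pi'$ pointwise and conjugates $\Pi''$ by $c$.

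By \eqref{ext}, $m$ centralizes $\rho(\Pi')$, so $\rho(\Pi')\subset T$. Also $z=\rho(c)^{-e_F}m\in T$ centralizes $\rho(\Pi'')$. If $z\neq1$, the whole image of $\rho$ lies in $N(T)$, which is excluded. Hence $m=\rho(c)^{e_F}$. Finally $c^{\pm1}$ is a product in $\Pi'$ of at most $n$ loops around punctures, and $\chi\circ\rho$ sends each of them to some $\lambda_i^{\pm1}$.
\end{proof}

\section{Construction of a fibration}\label{secfib}
\subsection{Short relations}
Fix a very ample divisor $H$ on $\Mb_{0,n+1}$, and let $S$ be the surface cut out by $n-4$ general members of $|H|$. The curves $\Gamma_I=\Delta_I\cap S$ are smooth and connected, and they cross normally. Choose $\kappa\geq2$ such that, for every $I$,
\[|\Gamma_I^2|+\sum_{J\neq I}\Gamma_I\cdot\Gamma_J\leq\kappa,\]
and set
\[c_n=2n\kappa,\qquad R=c_nD\geq16.\]
The constant $c_n$ does not depend on $\rho$ or $k$. For $n=4$, each $\Gamma_I$ is a $(-1)$-curve that meets three others, so we can take $\kappa=4$ and $c_4=32$.

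\begin{definition}
A \emph{short relation} is a vector $u\in\Z^r$ with $\lambda^u=1$ and $\|u\|\leq R$.
\end{definition}

If there are $r$ independent short relations, they generate a subgroup of index at most $R^r$ in $\Z^r$, by Hadamard's inequality. Then $|M_\rho|\leq R^r$.

\emph{For the rest of section~\ref{secfib} we suppose that $M_\rho$ has more than $R^r$ elements.} There is then a nonzero linear form $\nu:\Z^r\to\Z$ that vanishes on all short relations.

We attach an integer $b_F\geq0$ to each boundary component. If the monodromy of a meridian of $F$ lies in a torus and has order greater than $2$, we put $b_F=|\nu(u)|$, with $u$ as in Lemma~\ref{meridian}. This is well defined: for two choices $u,u'$, one of the vectors $e_F(u\pm u')$ is a relation of norm at most $2nD\leq R$. In all other cases we put $b_F=0$. Consider the effective Cartier divisor
\[Z=\sum_F b_FF^\sharp.\]

The form $\nu$ is nonzero on some basis vector of $\Z^r$. Renumber the punctures so that this vector corresponds to the local monodromy $h$ at $x_1$. No nonzero multiple of this vector is a short relation, so
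\begin{equation}\label{bigorder}
h\text{ lies in a torus and has order greater than }16\text{, possibly infinite.}
\end{equation}
Let $F_1$ be the boundary component on which $x_0=x_1$. Its meridian is the loop around $x_1$ in a fiber of $E\to B$. Hence $b_{F_1}>0$ and $Z\neq0$.

\subsection{Properties of the divisor}
Put $L=p^*H$, an ample divisor on $\Eb$.

\begin{proposition}\label{nef}
If $b_F>0$, then $Z\cdot F^\sharp\cdot L^{n-4}\geq0$.
\end{proposition}
\begin{proof}
Let $\Delta_I=p(F)$ and $\Gamma=\Gamma_I$. Remove from $\Gamma$ small disks around the points $a$ where it meets the other $\Gamma_J$. Let $N$ be the boundary of a thin tubular neighborhood of $\Gamma$ in $S$, restricted to what remains. It is an oriented circle bundle contained in $\M_{0,n+1}$. Its fiber $\mu$ is a meridian of $\Delta_I$ and is central in $\pi_1(N)$. Over the boundary of the disk around $a\in\Gamma_J$, it contains a meridian $\mu_a$ of $\Delta_J$. As in Mumford \cite{Mumford}, the Euler number of the normal bundle gives the relation
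\[\Gamma^2\,[\mu]+\sum_a[\mu_a]=0\quad\text{in }H_1(N,\Z).\]

Let $N'$ be a connected component of $p^{-1}(N)$ that lies near $F$, and let $\delta\leq D$ be its degree over $N$. The transfer $H_1(N,\Z)\to H_1(N',\Z)$ sends a loop to the sum of its closed lifts. The lifts of $\mu$ are $\delta/e_F$ meridians of $F$, all homologous to one of them, $\mu_F$. Thus
\begin{equation}\label{transfer}
\Gamma^2\,\frac{\delta}{e_F}\,[\mu_F]+\sum_\ell[\ell]=0\quad\text{in }H_1(N',\Z),
\end{equation}
where $\ell$ runs over the closed lifts in $N'$ of all the $\mu_a$. Each $\ell$ is a meridian of a boundary component $F(\ell)$, and has degree $e_\ell=e_{F(\ell)}$ over $\mu_a$. For each $a$, these degrees add up to $\delta$.

The element $\hat\rho(\mu_F)$ lies in a torus $T$ and has order greater than $2$. As $\mu_F$ is central, $\hat\rho(\pi_1(N'))\subset T$. Choose the coordinate $\chi$ of $T$ so that
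\[\chi\hat\rho(\mu_F)=\lambda^{e_Fu},\qquad\|u\|\leq n,\qquad\nu(u)=b_F.\]
If $\hat\rho(\ell)^2=1$, put $u_\ell=0$. Otherwise let $u_\ell$ be given by Lemma~\ref{meridian}. In both cases
\[\chi\hat\rho(\ell)^2=\lambda^{2e_\ell u_\ell},\qquad\|u_\ell\|\leq n,\qquad|\nu(u_\ell)|=b_{F(\ell)}.\]
Apply $(\chi\hat\rho)^2$ to \eqref{transfer}. We find that $2(\Gamma^2\delta u+\sum e_\ell u_\ell)$ is a relation of norm at most $2n\kappa\delta\leq R$. So $\nu$ vanishes on it, and
\begin{equation}\label{ineq}
\Gamma^2\,\delta\, b_F+\sum_\ell e_\ell\, b_{F(\ell)}\ \geq\ \Gamma^2\,\delta\,\nu(u)+\sum_\ell e_\ell\,\nu(u_\ell)=0.
\end{equation}

We now sum \eqref{ineq} over all the $N'$ near $F$. The degrees $\delta$ add up to $e_F\deg(F\to\Delta_I)$. By the projection formula, the first terms therefore add up to $b_F\,F^\sharp\cdot F^\sharp\cdot L^{n-4}$.

Let $F'\neq F$ be a boundary component that meets $F$, lying over $\Delta_J$. At a point $a\in\Gamma\cap\Gamma_J$, the equations of $\Delta_I$, $\Delta_J$ and $S$ form a system of local coordinates. So $F'^\sharp\cdot F^\sharp\cdot L^{n-4}$ is the sum of the local degrees of $p$ at the points $y\in F\cap F'$ that lie over such points $a$. The local degree at $y$ is the total degree of the lifts of $\mu_a$ near $y$. Hence this intersection number is the sum of the $e_\ell$ with $F(\ell)=F'$, taken over all the $N'$.

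The sum of the left-hand sides of \eqref{ineq} is thus $Z\cdot F^\sharp\cdot L^{n-4}$.
\end{proof}

Let $Z_1$ be the connected component of the support of $Z$ that contains $F_1$, and let $T$ be the torus that contains $h$.

\begin{lemma}\label{neighborhood}
There is a connected open neighborhood $W$ of $Z_1$ in $\Eb$ such that $\hat\rho(\pi_1(W\cap E))\subset N(T)$, for a suitable path to the base point.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the local system of sets on $E$ given by the action of $\hat\rho$ on unordered pairs of points of $\Pu(k)$, and let $j:E\to\Eb$ be the inclusion. Take $y\in Z_1$ and a neighborhood $V$ as in section~\ref{boundary}. The monodromy group of $V\cap E$ is abelian. For each component $F$ of $Z_1$ through $y$, it contains the monodromy of a meridian of $F$, which lies in a torus and has order greater than $2$. So it is contained in this torus, and all these meridians have the same pair of fixed points.

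This pair defines a germ of section of $j_*\mathcal P$ at $y$. It induces the germ defined in the same way at each nearby point of $Z_1$. We obtain a section of $j_*\mathcal P$ along the compact set $Z_1$, and such a section extends to a connected open neighborhood $W$. By normality $W\cap E$ is connected. Its monodromy preserves the pair of fixed points of a meridian of $F_1$.
\end{proof}

\subsection{Conclusion}
We shall use two known results.

\begin{theorem}[Hodge index theorem, {\cite[section 7]{Kleiman}}]\label{hodge}
Let $X$ be an irreducible projective variety of dimension $m\geq2$, with an ample divisor $L$. If $A$ is a Cartier divisor with $A\cdot L^{m-1}=0$ and $A^2\cdot L^{m-2}\geq0$, then $A$ is numerically trivial.
\end{theorem}

\begin{theorem}[Totaro, {\cite[Theorem 2.1]{Totaro}}]\label{totaro}
On a smooth complex projective variety $X$, take three or more nonzero effective divisors that are connected and pairwise disjoint, and whose classes in $H^2(X,\Q)$ are proportional. They are positive rational multiples of fibers of one morphism, with connected fibers, from $X$ onto a smooth curve.
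\end{theorem}

\begin{proposition}\label{factor}
There are a morphism $f$ from $\Eb$ onto a smooth curve $C$, a Zariski dense open set $C_0\subset C$ and a representation $\sigma:\pi_1(C_0)\to\PGL(k)$ such that $\hat\rho=f^*\sigma$ on $E\cap f^{-1}(C_0)$.
\end{proposition}
\begin{proof}
By \eqref{bigorder} and Lemma~\ref{groups}, $G$ has a finite quotient $Q$ in which the image of $G\cap N(T)$ has index at least $3$. Let $X\to\Eb$ be the normalization in the Galois covering of $E$ with group $Q$. By Lemma~\ref{neighborhood}, the preimage of $W\cap E$ has at least three connected components. Since $X$ is normal, so has the preimage of $W$, and each component maps onto $W$. The pull-back $Z'$ of $Z$ is therefore a sum of at least three disjoint connected effective Cartier divisors $Z'_i$.

We still write $L$ for the pull-back of $L$ to $X$. The projection formula and Proposition~\ref{nef} give
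\[(Z'_i)^2\cdot L^{n-4}=Z'\cdot Z'_i\cdot L^{n-4}\geq0.\]
For $i\neq j$, choose positive integers $a,b$ such that $A=aZ'_i-bZ'_j$ satisfies $A\cdot L^{n-3}=0$. As $Z'_i$ and $Z'_j$ are disjoint, $A^2\cdot L^{n-4}\geq0$. By Theorem~\ref{hodge}, the $Z'_i$ are numerically proportional.

Apply Theorem~\ref{totaro} to their pull-backs on a resolution of $X$. The resulting fibration contracts exactly the curves on which the pull-back of $Z'$ has degree zero. In particular it contracts the fibers of the resolution, so it descends to a morphism $X\to C'$. Since $Z'$ is $Q$-invariant, $Q$ permutes the fibers and acts on $C'$. Passing to the quotient, we get
\[f:\Eb\to C=C'/Q.\]
Its fibers are connected, and $Z_1$ is the support of one of them.

The general fiber of $f$ is normal, hence irreducible. So there is a Zariski dense open set $C_0$ over which $U=E\cap f^{-1}(C_0)$ is a topological fiber bundle with connected fibers \cite[Corollaire 5.1]{Verdier}. For such a fiber $\Phi$, the sequence
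\[\pi_1(\Phi)\to\pi_1(U)\to\pi_1(C_0)\to1\]
is exact, and $\pi_1(U)$ surjects onto $\pi_1(E)$. Thus $\hat\rho(\pi_1(\Phi))$ is normal in $G$. By properness of $f$ we may choose $\Phi\subset W$, so this group lies in $N(T)$. It is trivial by Lemma~\ref{groups}, and $\hat\rho|_U$ factors through $\pi_1(C_0)$.
\end{proof}

\section{Ramified coverings}\label{seccover}
The counts in this section are of the kind made in \cite{Doran,Diarra}. We give them in full.

\subsection{Orbits of special pull-backs}
\begin{proposition}\label{special}
A special pull-back has a finite orbit, of size bounded by an absolute constant.
\end{proposition}
\begin{proof}
In each line of the table there are $d-1$ ramified points over $0$ and $1$. So $f^{-1}\{0,1,\infty\}$ has $n+d-1$ points. By the Riemann--Hurwitz formula, $f$ has $n-3$ other critical points. Let $\mathcal H$ be the connected Hurwitz space obtained by moving their values, with the $x_i$ labelled. It is smooth of dimension $n-3$, and the points $x_i$ define a morphism $\mathcal H\to\M_{0,n}$.

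A tangent vector in the kernel of its differential is a first order deformation $\dot f$ of $f$ that fixes the $x_i$ and preserves the indices over $0,1,\infty$. The vector field $(\dot f/f')\,\partial_z$ on $\Pu$ then vanishes at the $n$ points $x_i$. Its poles are at most simple and lie among the $n-3$ other critical points. As the tangent bundle of $\Pu$ has degree $2$, we get $\dot f=0$.

So $\mathcal H\to\M_{0,n}$ is dominant, and the image of $\pi_1(\mathcal H)$ has finite index in $\pi_1(\M_{0,n})$. The pull-back of $\sigma$ is a local system on the whole family of punctured spheres over $\mathcal H$. Hence this image fixes the class of $f^*\sigma$. Finally there are only finitely many spaces $\mathcal H$.
\end{proof}

\begin{remark}
In every characteristic, $\PGL(k)$ contains elements $s_0,s_1$ of orders $2$ and $3$ whose product has any prescribed multiplier. The exception in Theorem~\ref{thmB} is therefore necessary.
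\end{remark}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose $M_\rho$ has more than $(c_nD)^r$ elements, and take $f,\sigma$ from Proposition~\ref{factor}. The part of $\Eb$ over $B$ is a $\Pu$-bundle. For $b\in B$, let $f_b:\Pu\to C$ be the restriction of $f$ to the fiber. Its degree $d$ does not depend on $b$. It is positive, since otherwise $\rho$ would be trivial. So $C\simeq\Pu$.

Let $y_1,\ldots,y_s$ be the points where $\sigma$ has nontrivial local monodromy, and let $m_j\in\{2,3,\ldots,\infty\}$ be the orders. As $\rho$ is admissible, the punctures $x_i$ are exactly the points over some $y_j$ whose index is not a multiple of $m_j$.

For some $b$, the map $f_b$ has at least $n-3$ critical values other than the $y_j$. Indeed, up to isomorphism there are finitely many maps of degree $d$ with given critical values. So these values determine $b$ up to finitely many choices, while $\dim B=n-3$.

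Fix such a $b$. Let $r_j\leq d/m_j$ be the number of points over $y_j$ that are not punctures. The Riemann--Hurwitz formula gives $2d-2\geq sd-n-\sum r_j+(n-3)$, that is
\begin{equation}\label{RH}
\sum_{j=1}^s r_j\geq(s-2)d-1.
\end{equation}
If equality holds, the critical points that do not lie over the $y_j$ are simple, with distinct values. Note that $d\geq2$, since $n-3>0$.

Say $y_1=f_b(x_1)$, so that $m_1>16$ by \eqref{bigorder}. As $\sigma$ is non-elementary, $s\geq3$. If $s=3$, then $(m_2,m_3)\neq(2,2)$, because two involutions normalize the cyclic group generated by their product. Hence
\[\theta:=s-2-\sum_{j\geq2}\frac1{m_j}\]
is at least $1/6$, and at least $1/2$ if $s\geq4$. By \eqref{RH}, $d(\theta-1/m_1)\leq1$. This gives $d<10<m_1$, so $r_1=0$. Using \eqref{RH} again, we get $d\theta\leq1$.

If $s\geq4$, then $d=2$ and $\sum r_j\geq3$. This is impossible, since the points counted by the $r_j$ are critical. So $s=3$ and $d\leq6$. Suppose $m_2\leq m_3$ and normalize $(y_1,y_2,y_3)=(\infty,0,1)$. We have
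\[\lfloor d/m_2\rfloor+\lfloor d/m_3\rfloor\geq r_2+r_3\geq d-1.\]
The solutions $(d;m_2,m_3)$ are $(2;2,m_3)$ with $m_3\geq3$, and
\[(3;2,3),\quad(3;3,3),\quad(4;2,4),\quad(4;2,3),\quad(6;2,3).\]
In each case both inequalities are equalities. The case $(3;3,3)$ gives $n\leq3$. For $d=2$, the condition $n\geq4$ forces the fiber over $1$ to be unramified. The five remaining cases are then the five lines of the table, and $\rho$ is the special pull-back $f_b^*\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Elementary groups are solvable, so the tuple defines an admissible representation in $\PGL(\overline{\FF}_q)$. An element of order $N$ prime to $q$ has a multiplier of order $N$. Hence $|M_\rho|\geq N$, and Theorem~\ref{thmB} applies.
\end{proof}

\section{Dehn twists and traces}\label{sectwist}
\subsection{First results}
In this section representations take values in $\SL(k)$. The next two lemmas are standard over $\C$; compare \cite{CL,BGMW}.

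\begin{lemma}\label{traces}
\begin{enumerate}
\item There are finitely many simple closed curves such that the trace of each element of $\Pi_{g,n}$ is a universal polynomial over $\Z$ in their traces.
\item If $g\geq1$, all traces are integral over the ring generated by the traces of nonseparating simple closed curves.
\item An irreducible representation whose traces form a finite set, or a bounded set, has finite, respectively bounded, image.
\end{enumerate}
\end{lemma}
\begin{proof}
All traces are polynomials over $\Z$ in finitely many of them \cite{Horowitz}. Each of those is a polynomial in traces of simple curves: use the identity $\tr\alpha\beta=\tr\alpha\tr\beta-\tr\alpha\beta^{-1}$ at a double point and induct on the number of double points. This proves (1).

If $g\geq1$, a separating curve is a boundary component of an embedded two-holed torus, whose other boundary component may bound a disk. This subsurface is a thickening of three simple loops $\alpha,\beta,\gamma$ that cross pairwise at one common point. For suitable orientations, its boundary curves are $\alpha\beta\gamma$ and $\alpha\gamma\beta$. By Fricke's relations \cite[section 5]{Goldman}, their traces are the roots of a monic quadratic polynomial over the ring generated by the traces of $\alpha,\beta,\gamma,\alpha\beta,\beta\gamma,\alpha\gamma$. These six classes are represented by nonseparating simple curves. With (1), this proves (2).

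For (3), the image contains a basis $g_1,\ldots,g_4$ of the matrix algebra, and $g\mapsto(\tr gg_i)_i$ is a linear isomorphism.
\end{proof}

We call a group of matrices \emph{triangular} if it is upper triangular or lower triangular in the given basis. For reducible representations, orbits are understood to be orbits of characters.

\begin{lemma}\label{twist}
Let $c$ be a simple closed curve with $\rho(c)=\mathrm{diag}(t,t^{-1})$. Suppose either that the orbit of $\rho$ is finite and $t$ is not a root of unity, or that the orbit is bounded and $|t|\neq1$.
\begin{enumerate}
\item If $c$ is nonseparating, then $\rho$ is elementary.
\item If $c$ is separating, let $G',G''$ be the images of the fundamental groups of its two sides. Then
\begin{equation}\label{offdiag}
a_{21}b_{12}=a_{12}b_{21}=0\qquad\text{for all }a\in G',\ b\in G''.
\end{equation}
In particular $G'$ or $G''$ is triangular.
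\end{enumerate}
\end{lemma}
\begin{proof}
Under either hypothesis, a trace that is a Laurent polynomial in $t^j$ along the powers $\tau_c^j$, $j\in\Z$, of the Dehn twist must be a constant polynomial.

In case (1), $\Pi_{g,n}$ is generated by the group $\Pi'$ of the cut surface and a loop $\beta$ that crosses $c$ once. The twist fixes $\Pi'$ and sends $\beta$ to $\beta c$. For $\alpha\in\Pi'$,
\[\tr\rho(\alpha\beta c^j)=\rho(\alpha\beta)_{11}t^j+\rho(\alpha\beta)_{22}t^{-j}.\]
So all the $\rho(\alpha\beta)$ are antidiagonal, and the image of $\rho$ preserves the pair of coordinate axes.

In case (2), we use
\[\tr\big(a\rho(c)^jb\rho(c)^{-j}\big)=a_{11}b_{11}+a_{22}b_{22}+a_{21}b_{12}t^{2j}+a_{12}b_{21}t^{-2j}.\qedhere\]
\end{proof}

In genus zero, let $\xi_i^{\pm1}$ be the eigenvalues of the local monodromy at $x_i$, and put
\[\Xi=\Big\{\prod\xi_i^{\varepsilon_i}\ :\ \varepsilon_i\in\{-1,0,1\}\Big\}.\]
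This finite set is constant along the orbit. If one side of a simple closed curve has triangular image, the eigenvalues of the curve belong to $\Xi$.

\subsection{Main result}
\begin{proof}[Proof of Theorem~\ref{thmA}]
The orbit is clearly finite in cases (1) and (2), and it is finite in case (3) by Proposition~\ref{special}.

Conversely, suppose the orbit is finite and neither (2) nor (3) holds. We lift $\rho$ to $\SL(k)$, after adding a puncture if $n=0$. There are finitely many lifts, so the orbit remains finite. Let $p$ be the characteristic. We claim that all traces lie in $\overline{\FF}_p$.

If $g\geq1$, the eigenvalues of nonseparating simple curves are roots of unity, by Lemma~\ref{twist}. The claim follows from Lemma~\ref{traces}(2).

If $g=0$, then $n\geq4$ and Theorem~\ref{thmB} shows that $M_\rho$ is finite. So $\Xi$ consists of roots of unity. By Lemma~\ref{twist}, the eigenvalues of all simple closed curves are roots of unity, and the claim follows from Lemma~\ref{traces}(1).

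Since the traces generate a finitely generated ring, they lie in a finite field. The image is finite by Lemma~\ref{traces}(3).
\end{proof}

\subsection{Bounded orbits}
Now $k$ is either $\C$ or a field with a non-archimedean absolute value. A matrix is \emph{loxodromic} if its eigenvalues do not have absolute value $1$. We use the same word for a loop with such an image.

\begin{lemma}\label{four}
If a character of $\Pi_{0,4}$ has an infinite bounded orbit, then no puncture is loxodromic.
\end{lemma}
\begin{proof}
Take standard generators with $\gamma_1\gamma_2\gamma_3\gamma_4=1$, with traces $t_i=\xi_i+\xi_i^{-1}$. Let $x,y,z$ be the traces of $\gamma_1\gamma_2$, $\gamma_2\gamma_3$, $\gamma_1\gamma_3$. Together with the $t_i$ they determine the character, and they satisfy \cite[section 5]{Goldman}
\begin{equation}\label{fricke}
x^2+y^2+z^2+xyz=P_1x+P_2y+P_3z+P_0,
\end{equation}
where $P_0=4-\sum t_i^2-t_1t_2t_3t_4$ and
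\[P_1=t_1t_2+t_3t_4,\qquad P_2=t_1t_4+t_2t_3,\qquad P_3=t_1t_3+t_2t_4.\]
Expanding the left-hand side, one checks the identity
\begin{multline}\label{quartic}
(X^2-t_1t_2X+t_1^2+t_2^2-4)(X^2-t_3t_4X+t_3^2+t_4^2-4)\\
=X^4-P_1X^3-(P_0+4)X^2+(4P_1-P_2P_3)X+P_2^2+P_3^2+4P_0.
\end{multline}
The roots are $w+w^{-1}$, for $w=\xi_1\xi_2^{\pm1}$ and $w=\xi_3\xi_4^{\pm1}$. It suffices to show that these four numbers $w$ have absolute value $1$.

Over $\C$, Cantat and Loray \cite[Theorem C]{CL} prove that the cubic \eqref{fricke} carries an infinite bounded orbit only if its coefficients are those of some $\mathrm{SU}(2)$-representation. The roots of \eqref{quartic} then lie in $[-2,2]$.

Suppose $k$ is non-archimedean. We claim that $c=\gamma_1\gamma_2$ is loxodromic at only finitely many points of the orbit. At such a point, diagonalize $\rho(c)$. By Lemma~\ref{twist} its eigenvalues lie in $\Xi$. They determine the diagonal entries of $\rho(\gamma_1),\rho(\gamma_2),\rho(\gamma_3)$, since we know the traces of these matrices and those of $c^{-1}\gamma_1=\gamma_2^{-1}$, $\gamma_2c^{-1}=\gamma_1^{-1}$ and $c\gamma_3=\gamma_4^{-1}$. By \eqref{offdiag}, the diagonal entries determine $y$ and $z$. This proves the claim. After a change of generators, it applies to every nonperipheral simple closed curve.

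The six functions $x$, $y$, $z$, $P_1-yz-x$, $P_2-xz-y$, $P_3-xy-z$ are traces of such curves. So at some point of the orbit they all have absolute value at most $1$. The same then holds for $P_1,P_2,P_3$, for $P_0$ by \eqref{fricke}, and hence for the roots of \eqref{quartic}.
\end{proof}

\begin{proposition}\label{boundedfinite}
Let $\rho:\Pi_{0,n}\to\SL(k)$ have a bounded orbit. If some simple closed curve is loxodromic, then some puncture is loxodromic and the orbit is finite.
\end{proposition}
\begin{proof}
By Lemma~\ref{twist}, the eigenvalues of a loxodromic simple curve lie in $\Xi$. So some puncture is loxodromic.

We claim that the eigenvalues of every simple closed curve $c$ are roots of unity or lie in $\Xi$. Suppose not, and diagonalize $\rho(c)$. Then neither side of $c$ has triangular image. Put the base point on $c$. After renumbering the punctures, choose standard generators such that $c=\gamma_1\cdots\gamma_m$ and $\gamma_1$ is loxodromic.

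Let $\alpha$ be a loxodromic simple loop in the side that contains $\gamma_1$. For $j>m$, a regular neighborhood of $\alpha\cup c\cup\gamma_j$ is a four-holed sphere with a boundary component parallel to $\alpha$. Its pure mapping classes extend to the whole surface, so the restriction of $\rho$ has a bounded orbit. This orbit is finite by Lemma~\ref{four}. Lemma~\ref{twist}, applied to this subsurface, gives
\[\rho(\alpha)_{21}\rho(\gamma_j)_{12}=\rho(\alpha)_{12}\rho(\gamma_j)_{21}=0.\]
The $\rho(\gamma_j)$, $j>m$, do not generate a triangular group. Hence $\rho(\alpha)$ is diagonal.

This applies to $\gamma_1$ and to the simple loops $\gamma_i^{-1}\gamma_1\gamma_i$, $2\leq i\leq m$. So each of these $\rho(\gamma_i)$ is diagonal or antidiagonal. They are not all diagonal, but $\rho(c)$ is. Hence two of them, $\rho(\gamma_i)$ and $\rho(\gamma_j)$ with $2\leq i<j\leq m$, are antidiagonal.

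The simple loops $\gamma_i\gamma_j$ and $\gamma_1\gamma_i\gamma_j$ have diagonal images, and at least one of them is loxodromic. One of its sides contains $\gamma_i$, and the other contains $\gamma_{m+1},\ldots,\gamma_n$. Neither side has triangular image, which contradicts Lemma~\ref{twist}. The claim is proved.

The traces of $\rho$ lie in a finitely generated field. Such a field contains only finitely many numbers $\zeta+\zeta^{-1}$ with $\zeta$ a root of unity. So the traces of all simple closed curves form a finite set. By Lemma~\ref{traces}(1), the orbit is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The orbit is bounded in the three listed cases, by Proposition~\ref{special} for the last one. Conversely, suppose the orbit is bounded and the image is not. By Lemma~\ref{traces}(3), some trace has absolute value greater than $1$.

If $g\geq1$, Lemma~\ref{traces}(2) gives a loxodromic nonseparating curve. This contradicts Lemma~\ref{twist}(1). So $g=0$, and some simple closed curve is loxodromic by Lemma~\ref{traces}(1). By Proposition~\ref{boundedfinite}, the orbit is finite and $M_\rho$ is infinite. If $n\geq4$, Theorem~\ref{thmB} shows that the projectivization of $\rho$ is a special pull-back.
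\end{proof}

\end{document}
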